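# The sharp threshold for embedded eigenvalues of Pauli and Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hundertmark and Kovařík proved that the three-dimensional Pauli operator has no eigenvalues above an explicit threshold determined by the fields at infinity. We lower this threshold. A scalar potential of size a/|x|, or a matrix potential of that size with slowly varying eigenspaces, contributes 2a/π instead of a. We show that the new threshold is attained for all values of its four parameters. The bound holds in every dimension. In particular, Kato's bound E ≤ a² for −Δ+V with limsup |x||V(x)| = a improves to the optimal E ≤ 4a²/π², with no symmetry assumption.

## 1. Introduction

### Previous results

Put
$$\Lambda(s,\omega_2)=\tfrac14\Big(s+\sqrt{s^2+2\omega_2}\Big)^2 .$$
Consider the Pauli operator $(\sigma\cdot(-i\nabla-A))^2+V^s+V^\ell$ in $\mathbb R^3$, with $B=\operatorname{curl}A$. Let $\beta,\omega_1,\omega_2$ be asymptotic upper bounds, in a quadratic form sense, for $|B\times x|$, $|x||V^s|$ and $x\cdot\nabla V^\ell$. Hundertmark and Kovařík [HK, Theorem 6.5] proved that there is no eigenvalue above $\Lambda(\beta+\omega_1,\omega_2)$.

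The same threshold was obtained for magnetic Schrödinger operators in [AHK]. It contains Kato's bound $\omega_1^2$ [K] and the Agmon–Simon bound $\omega_2/2$. Results of a different kind exclude all eigenvalues under global smallness conditions [CFK].

In one dimension, and hence for radial potentials, Kato's bound can be replaced by the optimal $4\omega_1^2/\pi^2$. This is due to Atkinson and Everitt [AE]; see also [R], and [L] for Halvorsen's earlier examples. Those proofs use ODE methods. I know of no earlier result giving this constant for non-radial potentials, or lowering the threshold of [HK].

### Setting

Let $d\ge2$, $r=|x|$, $\hat x=x/r$ and $\Omega_R=\{r>R\}$. Fix $R_0\geq 1$. Let $\gamma_1,\dots,\gamma_d:\mathbb C^N\to\mathbb C^{N'}$ be matrices with $\gamma_j^*\gamma_l+\gamma_l^*\gamma_j=2\delta_{jl}$. For real $\xi$, the matrix $\gamma(\xi)=\sum\xi_j\gamma_j$ satisfies $|\gamma(\xi)z|=|\xi||z|$. Put
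$$\Pi=-i\nabla-A,\qquad D=\sum\gamma_j\Pi_j,\qquad H=D^*D+V .$$
The choice $\gamma_j=\sigma_j$ gives the Pauli operator. The choice $\gamma_jz=\mathbf e_j\otimes z$ gives $\Pi^2+V$.

Inner products are linear in the second argument. Let $X_R$ be the closure of $C_c^\infty(\Omega_R;\mathbb C^N)$ in the norm $\|\varphi\|_X^2=\|\Pi\varphi\|^2+\|\varphi\|^2$, and let $X=X_{R_0}$. Write $Z\preceq c$ if for every $\varepsilon>0$ there is $R$ such that
$$\langle\varphi,Z\varphi\rangle\le c\|\varphi\|^2+\varepsilon\|\varphi\|_X^2\qquad(\varphi\in X_R).$$
The pointwise bound $Z(x)\le c+o(1)$ is sufficient. Our hypotheses concern only $\Omega_{R_0}$.

**(H1)** $A\in L^2_{\rm loc}$ is real, $x\cdot A=0$, and $b:=\partial_r(rA)\in L^2_{\rm loc}$. For $d=3$ one has $b=B\times x$.

**(H2)** $V=v+W+U$, with locally integrable Hermitian summands. The functions $|b|^2$, $r^2v^2$, $r^2W^2$, $U$ and the distribution $x\cdot\nabla U$ define bounded forms on $X$. For some $c_0>0$ and $C$,
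$$\|D\varphi\|^2+\langle\varphi,V\varphi\rangle\ge c_0\|\varphi\|_X^2-C\|\varphi\|^2\qquad(\varphi\in X).\tag{1}$$

**(H3)** There are $\beta,\omega_0,\omega_1,\omega_2\ge0$ with
$$|b|^2\preceq\beta^2,\quad r^2v^2\preceq\omega_0^2,\quad r^2W^2\preceq\omega_1^2,\quad x\cdot\nabla U\preceq\omega_2,\quad U\preceq0 .$$
If $\omega_0>0$, we also require $-U\preceq0$.

**(H4)** $v=\sum_jv_jP_j$ is a finite sum, where the $v_j$ are real functions and the $P_j(x)$ are orthogonal projections with $\sum P_j=1$. The gradients $\nabla P_j$ are bounded, and $\partial_rP_j\to0$ uniformly as $r\to\infty$.

Every scalar or diagonal $v$ satisfies (H4). No smoothness of the $v_j$ is required.

The hypotheses of [HK, Theorem 6.5] imply (H1)–(H4) with $v=0$, $W=V^s$, $U=V^\ell$. Here $x\cdot\nabla V^\ell$ is understood as a bounded form, as in [HK, Corollary 5.8], and (1) follows from [HK, Assumption 3.5 and Lemma 4.2].

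A *solution* of $H\psi=E\psi$ is a function $\psi$ that satisfies the equation weakly and has $\zeta\psi\in X$ for all $\zeta\in C_c^\infty(\Omega_{R_0})$.

### New results

Put
$$s=\beta+\frac2\pi\,\omega_0+\omega_1 .$$

**Theorem A.** *Assume (H1)–(H4). Let $0<\theta\le1$ and $E>0$ satisfy*
$$2\theta E>2s\sqrt E+\omega_2 .\tag{2}$$
*Then every solution of $H\psi=E\psi$ with $r^{(\theta-1)/2}\psi\in L^2(\Omega_{R_0})$ vanishes outside a ball.*

For $\theta=1$, condition (2) says that $E>\Lambda(s,\omega_2)$.

**Corollary B.** *(a) Let $H$ be a Pauli operator as in [HK, Theorem 6.5]. For every decomposition of $V$ satisfying (H1)–(H4), $H$ has no eigenvalue above*
$$\Lambda\big(\beta+\tfrac2\pi\omega_0+\omega_1,\ \omega_2\big).$$
*(b) If $V$ is bounded and real on $\mathbb R^d$ and $\limsup|x||V(x)|=a$, then $-\Delta+V$ has no eigenvalue above $4a^2/\pi^2$.*

Taking $v=0$ in (a) gives the threshold of [HK]. If $V^s$ is an ordinary electric potential and $V^\ell$ vanishes at infinity, taking $v=V^s$ replaces their $\omega_1$ by $2\omega_1/\pi$.

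**Theorem C.** *Let $\beta,\omega_0,\omega_1,\omega_2\ge0$, $0<\theta\le1$ and $E>0$, and suppose that (2) fails.*

*(a) There is a Pauli operator on $\mathbb R^3$, with bounded $B$ and $V$, that satisfies (H1)–(H4) with these constants and has a solution $\psi$ on $\mathbb R^3$ of unbounded support with $(1+r)^{(\theta-1)/2}\psi\in L^2$.*

*(b) If $\beta=\omega_1=0$, the same holds in every dimension $d\geq2$ for an operator $-\Delta+V$ with bounded, real, radial $V$.*

*For $\theta=1$, $\psi$ is an eigenfunction.*

Thus a number $E>0$ is an eigenvalue of some Pauli operator in the class of Corollary B(a) if and only if $E\le\Lambda(s,\omega_2)$. The case $\omega_0=0$ shows that the factor $2/\pi$ is false for general matrix potentials, so a structural condition such as (H4) is necessary. The example in (a) uses a non-scalar $v$. I do not claim optimality in the smaller class of scalar $v$ when $\omega_0$ and $\beta+\omega_1$ are both positive.

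### Method

We use the weighted virial method of Froese, Herbst and the Hoffmann-Ostenhofs [FH, FHHH], in the gauge and form setting of [AHK, HK]. The virial contains the term $2\operatorname{Re}\langle rv\varphi,\partial_r\varphi\rangle$, which [AHK, HK] estimate by Cauchy–Schwarz. We show instead that approximate eigenfunctions near infinity are asymptotically band-limited along rays. We then apply a sharp $L^1$ inequality on each ray.

## 2. A sharp Bernstein inequality

**Lemma 1.** *If $f\in L^2(\mathbb R;\mathbb C^N)$ has Fourier transform supported in $[-k,k]$, then*
$$\int\big|(|f|^2)'\big|\le\frac{4k}\pi\int|f|^2 .$$

The classical Bernstein inequality gives the constant $2k$.

*Proof.* We first show that real trigonometric polynomials $T$ of degree at most $n\geq1$ satisfy
$$\int_0^{2\pi}|TT'|\le\frac{2n}\pi\int_0^{2\pi}T^2.\tag{3}$$
Let $T$ maximize $\int|TT'|/\int T^2$, with maximum $\lambda>0$. Then $T$ is not constant. After translating and scaling, $T(0)=1=\max|T|$. Since $T'(0)=0$, the functions
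$$S(t)=T'(t)\cot\frac t2,\qquad g(t)=\frac{1-T(t)^2}{\sin^2(t/2)}$$
are real trigonometric polynomials, of degrees at most $n$ and $2n-1$ respectively. Moreover $g\ge0$, $g\not\equiv0$, and $g(0)=-4T''(0)=-2S(0)$.

The function $TT'$ has finitely many zeros in a period. We may therefore differentiate the quotient along $T+\varepsilon S$, which gives
$$\int_0^{2\pi}\operatorname{sgn}(TT')\,(TS)'=2\lambda\int_0^{2\pi}TS .$$
The function $TS=TT'\cot(t/2)$ vanishes at every zero of $TT'$ in $(0,2\pi)$. Also, $TT'$ is negative just after $0$ and positive just before $2\pi$. Integrating between consecutive zeros shows that the left side equals $2S(0)=-g(0)$. On the right, integration by parts gives
$$2\int TS=\int(T^2-1)'\cot\frac t2=-\frac12\int g .$$
Hence $g(0)=\frac\lambda2\int g$. Quadrature at $2n$ equally spaced points is exact for $g$, so
$$\int_0^{2\pi}g=\frac\pi n\sum_{j=0}^{2n-1}g\Big(\frac{\pi j}n\Big)\ge\frac\pi n\,g(0)=\frac{\pi\lambda}{2n}\int_0^{2\pi}g .$$
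This proves (3).

Now let $f$ be real and scalar, with $\hat f\in C_c^\infty(-k,k)$. By Poisson summation, $f_L=\sum_jf(\cdot+jL)$ is an $L$-periodic trigonometric polynomial with frequencies in $[-k,k]$. Apply the rescaled form of (3) on $[-L/2,L/2]$ and let $L\to\infty$. We get $\int|ff'|\le\frac{2k}\pi\int f^2$. By density in $H^1$, this holds for all real $f\in L^2$ with spectrum in $[-k,k]$. For vector-valued $f$, sum over the real and imaginary parts of the components. ∎

## 3. Radial translations and the virial identity

In Sections 3–5 we assume (H1)–(H4). Write $E=k^2$ with $k>0$, and put
$$q(\phi,\varphi)=\langle D\phi,D\varphi\rangle+\langle\phi,(V-E)\varphi\rangle,\qquad \dot\varphi=\partial_r\varphi+\frac{d-1}{2r}\varphi,\qquad\Gamma=\gamma(\hat x).$$
We identify $\varphi$ isometrically with $r^{(d-1)/2}\varphi\in L^2(\mathbb R\times S^{d-1})$, extended by zero. In this picture the dot is $\partial_r$.

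Since $x\cdot A=0$, we have $\|\dot\varphi\|\le C\|\varphi\|_X$. By (H2), $|\langle\varphi,(v+W)\varphi\rangle|\le CR^{-1}\|\varphi\|_X^2$ on $X_R$. Thus $\pm(v+W)\preceq0$.

On test functions,
$$\Gamma^*D+D^*\Gamma=\sum_{j,l}\gamma_j^*\gamma_l\big(\hat x_j\Pi_l+\hat x_l\Pi_j-i\partial_j\partial_lr\big).$$
The bracket is symmetric in $j,l$, so the sum equals $2\hat x\cdot\Pi-i\Delta r$. This gives the following identity (compare [HK, Lemma 4.5]):
$$\langle\Gamma\phi,D\varphi\rangle+\langle D\phi,\Gamma\varphi\rangle=-2i\langle\phi,\dot\varphi\rangle\qquad(\phi,\varphi\in X).\tag{4}$$

Let $T_t$ be the unitary translation $u(r,\hat x)\mapsto u(r+t,\hat x)$. It commutes with $\Gamma$.

**Lemma 2.** *There is $C\ge2$ such that for $R\ge2R_0$, $|t|\le R/C$ and $\varphi\in X_R$, we have $T_t\varphi\in X_{R/2}$ and*
$$\|[\Pi,T_t]\varphi\|\le C|t|R^{-1}\|\varphi\|_X,\tag{5}$$
$$\|\dot\varphi\|^2\le\|D\varphi\|^2+CR^{-1}\|\varphi\|_X^2 .\tag{6}$$

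*Proof.* By density it suffices to treat test functions. In the polar picture, $\Pi=-i\hat x\partial_r+Y$, where
$$Y=r^{-1}\big(-i\nabla_S+i\tfrac{d-1}2\hat x-rA\big)$$
and $\nabla_S$ is the gradient on the unit sphere. The operator $Y:X\to L^2$ is bounded. Since $\partial_r(rA)=b$,
$$[\Pi,T_t]\varphi=\frac tr\,T_tY\varphi+\frac1r\int_0^tT_y\big(b\,T_{t-y}\varphi\big)\,dy .$$
Let $m=\sup_{|y|\le|t|}\|T_y\varphi\|_X$, which is finite. By (H2), the commutator has norm at most $C_1|t|m/R$. Hence $m\le\|\varphi\|_X+C_1|t|m/R$. For small $|t|/R$ this gives $m\le2\|\varphi\|_X$, and (5) follows.

Next put $\phi=t^{-1}(T_t-1)\varphi$ in (4). By (5),
$$\langle D\phi,\Gamma\varphi\rangle=\langle D\varphi,\Gamma\,t^{-1}(T_{-t}-1)\varphi\rangle+O(R^{-1}\|\varphi\|_X^2).$$
Letting $t\to0$ gives $2\|\dot\varphi\|^2\le2\|\dot\varphi\|\|D\varphi\|+CR^{-1}\|\varphi\|_X^2$, which implies (6). ∎

Define a bounded quadratic form on $X$ by
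$$\begin{aligned}\mathcal V(\varphi)={}&2\|D\varphi\|^2+2\operatorname{Re}\langle\gamma(b)\varphi,D\varphi\rangle+2\operatorname{Re}\langle r(v+W)\varphi,\dot\varphi\rangle\\&+\langle\varphi,(v+W)\varphi\rangle-\langle\varphi,(x\cdot\nabla U)\varphi\rangle .\end{aligned}$$

**Lemma 3.** *Let $R>R_0$ and $\varphi\in X_R$. Suppose that $q(\phi,\varphi)=\langle\phi,f\rangle$ for all $\phi\in X$, where $rf\in L^2$. Then*
$$\mathcal V(\varphi)=2\operatorname{Re}\Big\langle\dot\varphi+\frac{\varphi}{2r},\,rf\Big\rangle .$$

*Proof.* Let $S_t\varphi(x)=e^{dt/2}\varphi(e^tx)$. The generator of this group is $\varphi\mapsto r\dot\varphi+\varphi/2$. For test functions supported in $\Omega_R$ and small $|t|$, (H1) gives
$$e^{-t}S_{-t}\Pi S_t\varphi=\Pi\varphi+\int_0^te^{-y}S_{-y}(b\,S_y\varphi)\,dy.\tag{7}$$
The absorption argument of Lemma 2 shows that $S_t:X_R\to X$ is uniformly bounded for small $|t|$. By density it is strongly continuous.

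On test functions, (7) and the definition of $x\cdot\nabla U$ give $\frac d{dt}q(S_t\phi,S_t\varphi)=\mathcal V(S_t\phi,S_t\varphi)$, where $\mathcal V$ is polarized. Integrate this and take $\phi=S_{-t}\varphi$:
$$q(\varphi,S_t\varphi)-q(S_{-t}\varphi,\varphi)=\int_0^t\mathcal V(S_{y-t}\varphi,S_y\varphi)\,dy .$$
This identity extends to $X_R$ by density. For the given $\varphi$, the number $\langle\varphi,f\rangle$ is real, so the left side equals $\langle f,S_t\varphi-\varphi\rangle+\langle\varphi-S_{-t}\varphi,f\rangle$. Divide by $t$ and let $t\to0$, using that $(tr)^{-1}(S_t-1)\varphi\to\dot\varphi+\varphi/(2r)$ in $L^2$. ∎

## 4. The key estimate

**Proposition 4.** *Let $\varphi_n\in X_{R_n}$, with $R_n\to\infty$ and $\|\varphi_n\|=1$. Suppose that $(\varphi_n)$ is bounded in $X$ and that $\sup_{\|\phi\|_X\le1}|q(\phi,\varphi_n)|\to0$. Then*
$$\limsup_n\big|2\operatorname{Re}\langle rv\varphi_n,\dot\varphi_n\rangle\big|\le\frac4\pi\,\omega_0k .$$

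*Proof.* If $\omega_0=0$, then $\|rv\varphi_n\|\to0$ and we are done. Otherwise $\pm V\preceq0$, so the norm of the form $V$ on $X_R$ tends to zero as $R\to\infty$. We may assume that the $\varphi_n$ are test functions and that the upper limit is a limit.

**Step 1: radial convolutions.** For a compactly supported complex measure $h$ on $\mathbb R$, let $T_h=\int T_t\,dh(t)$. This is the Fourier multiplier in $r$ with symbol $m_h(\xi)=\int e^{it\xi}dh(t)$. By (5), $T_h\varphi_n$ is bounded in $X$ and $[D,T_h]\varphi_n\to0$. The same holds for $T_h^*T_h$, which is an operator of the same kind. Testing the approximate equation with $T_h^*T_h\varphi_n$ gives
$$\|DT_h\varphi_n\|^2=\langle DT_h^*T_h\varphi_n,D\varphi_n\rangle+o(1)=k^2\|T_h\varphi_n\|^2+o(1).\tag{8}$$

If $h\in C_c^\infty(\mathbb R)$ and $w_n=T_h\varphi_n$, then $\dot w_n=-T_{h'}\varphi_n$ is also bounded in $X$. Since $\partial_rP_j\to0$, we have in $L^2$
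$$P_jw_n=T_hP_j\varphi_n+o(1),\qquad P_j\dot w_n=(T_hP_j\varphi_n)^{\boldsymbol\cdot}+o(1).\tag{9}$$

**Step 2: the radial frequencies lie in $[-k,k]$.** Using the unitary Fourier transform in $r$, define probability measures
$$d\nu_n(\xi)=\sum_j\big\|\widehat{P_j\varphi_n}(\xi,\cdot)\big\|^2_{L^2(S^{d-1})}\,d\xi .$$
Their second moments are bounded. Along a subsequence they therefore converge weakly to a probability measure $\nu$.

By (4), $|\langle w_n,-i\dot w_n\rangle|\le\|w_n\|\|Dw_n\|$. Together with (8) and (9), this yields
$$\Big|\int\xi\,|m_h|^2d\nu\Big|\le k\int|m_h|^2d\nu\qquad(h\in C_c^\infty).$$
These symbols $m_h$ are dense in the Schwartz space, so the inequality holds for every Schwartz function. Choosing functions supported in $(k,\infty)$ or in $(-\infty,-k)$ shows that $\operatorname{supp}\nu\subset[-k,k]$.

**Step 3: smoothing.** Fix $\delta\in(0,1)$. Choose a probability density $h\in C_c^\infty$ with $|1-m_h|\le\delta$ on $[-k,k]$, and let $w_n=T_h\varphi_n$. Then $\limsup\|\varphi_n-w_n\|\le\delta$. Apply (8) to the unit point mass at $0$ minus $h$, and use (1). This gives $\limsup\|\varphi_n-w_n\|_X\le C\delta$. Consequently
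$$\limsup_n\big|\langle rv\varphi_n,\dot\varphi_n\rangle-\langle rvw_n,\dot w_n\rangle\big|\le C\delta,\tag{10}$$
with $C$ independent of $\delta$.

For $z=(z_1,z_2)\in\mathbb C^N\times\mathbb C^N$ put $p(z)=2\operatorname{Re}z_1^*z_2$. Let $Z_{n,j}=(P_jw_n,P_j\dot w_n)$. Then
$$2\operatorname{Re}\langle rvw_n,\dot w_n\rangle=\sum_j\int rv_j\,p(Z_{n,j})\,dx.\tag{11}$$

Let $u_{n,j}$ denote $T_hP_j\varphi_n$ in the polar picture. By (9),
$$\int|p(Z_{n,j})|\,dx=\iint\big|\partial_r|u_{n,j}|^2\big|\,dr\,d\hat x+o(1).$$
The function $(1+\xi^2)|m_h|^2$ is bounded, and $\nu_n(\{|\xi|\ge k+\delta\})\to0$. So the part of $u_{n,j}$ with frequencies $|\xi|\ge k+\delta$ tends to zero in $L^2$, together with its $r$-derivative. Apply Lemma 1 to the remaining part, for almost every $\hat x$. Since $|m_h|\le1$, we obtain
$$\limsup_n\sum_j\int|p(Z_{n,j})|\,dx\le\frac4\pi(k+\delta).\tag{12}$$

**Step 4: inserting the bound on $v$.** We claim that
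$$\int r|v_j|\,|p(Z_{n,j})|\le\omega_0\int|p(Z_{n,j})|+o(1).\tag{13}$$
This is immediate if $r|v|\le\omega_0+o(1)$ pointwise. In general, fix $\eta>0$ and set
$$\Theta(z)=\big(p(z)^2+\eta^2|z|^4\big)^{1/4}\frac z{|z|},\qquad\Theta(0)=0 .$$
Then $|p|\le|\Theta|^2\le|p|+\eta|z|^2$. The map $\Theta$ is smooth away from $0$ and homogeneous of degree one, hence Lipschitz. It commutes with multiplication by phases, so the chain rule gives $|\Pi\Theta(Z_{n,j})|\le C_\eta|\Pi Z_{n,j}|$ almost everywhere.

The two $\mathbb C^N$-components of $\Theta(Z_{n,j})$ are Lipschitz with compact support. For large $n$ they lie in $X_{R_n/2}$ with bounded norms, and they take values in the range of $P_j$. For each such component $\phi_n$, (H3) gives
$$\int r|v_j||\phi_n|^2\le\|\phi_n\|\,\|rv\phi_n\|\le\omega_0\|\phi_n\|^2+o(1).$$
Add the two components, let $n\to\infty$, and then let $\eta\to0$. This proves (13).

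The proposition follows from (10)–(13) on letting $\delta\to0$. ∎

## 5. Proofs of Theorem A and Corollary B

Let $\psi$ be as in Theorem A. Put $\tau=(\theta-1)/2\le0$ and
$$\mu_*=\sup\{\mu\ge0:\ r^\tau e^{\mu r}\psi\in L^2(\Omega_{R_0})\}.$$

### Weighted identities

For real radial $\zeta\in C_c^\infty(\Omega_{R_0})$ we have $D(\zeta\psi)=\zeta D\psi-i\zeta'\Gamma\psi$. The equation and (4) then give
$$q(\phi,\zeta\psi)=\langle\phi,-2\zeta'\dot\psi-\zeta''\psi\rangle,\qquad q(\zeta\psi,\zeta\psi)=\|\zeta'\psi\|^2.\tag{14}$$
By (1), $\|\zeta\psi\|_X\le C(\|\zeta\psi\|+\|\zeta'\psi\|)$. Apply this to differences of truncations. It follows that $\zeta\psi\in X_R$ for every smooth real radial $\zeta$ supported in $\Omega_R$ with $\zeta\psi,\zeta'\psi\in L^2$.

Let $R>R_0$. Let $\chi(r)$ be smooth, zero near $(-\infty,R]$, and one on $[R+1,\infty)$. We use the weights
$$F=\tau\log r+\mu r+\eta\,\frac{1-e^{-\epsilon r}}\epsilon,\tag{15}$$
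where $\eta,\epsilon>0$ and either $\mu=0$ or $0<\mu<\mu_*$. If $\mu_*=\infty$, we also use $F=\mu r$. Put
$$\mathcal N=\|\chi e^F\psi\|,\qquad\varphi=\mathcal N^{-1}\chi e^F\psi,\qquad g=-\mathcal N^{-1}e^F(2\chi'\dot\psi+\chi''\psi).$$
(If $\mathcal N=0$, there is nothing to prove.) Then $\varphi\in X_R$, and (14) gives $q(\phi,\varphi)=\langle\phi,f\rangle$ with
$$f=-2F'\dot\varphi+(F'^2-F'')\varphi+g.\tag{16}$$

If $\mu=0$, then $rF'$, $rF''$ and $rF'''$ are bounded. If $\mu>0$, then $r\varphi\in X$. In both cases $rf\in L^2$. Taking $\phi=\varphi$, applying Lemma 3, and integrating by parts, we obtain
$$q(\varphi,\varphi)=\|F'\varphi\|^2+O(\|g\|),\tag{17}$$
$$\mathcal V(\varphi)+4\langle\dot\varphi,rF'\dot\varphi\rangle=\big\langle\varphi,\big((rF'')'-2rF'F''\big)\varphi\big\rangle+O(\|rg\|\,\|\varphi\|_X).\tag{18}$$
The implied constants do not depend on $F$ or $R$.

### The case $\mu_*<\infty$ is impossible

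In (15) take $R=n$, $\mu=\mu_n:=\max(0,\mu_*-1/n)$ and $\eta=2/n$. Then $\mu+\eta>\mu_*$. By monotone convergence, $\mathcal N\to\infty$ as $\epsilon\downarrow0$, while $F$ stays bounded on $[n,n+1]$. Choose $\epsilon_n\le1$ so small that $\|rg\|\le1/n$. Call the resulting functions $F_n,\varphi_n,f_n$. On $r\ge n$,
$$|F_n'-\mu_*|+|rF_n''|+|(rF_n'')'|\le C/n,\qquad rF_n'\ge\tau+n\mu_n .$$

By (17) and (1), the sequence $\varphi_n$ is bounded in $X$. Pass to a subsequence along which $\|D\varphi_n\|\to\kappa$. Since $V\preceq0$, (17) gives $\kappa^2\ge E+\mu_*^2$, so $\kappa\ge k$. By (18),
$$\mathcal V(\varphi_n)+4(\tau+n\mu_n)\|\dot\varphi_n\|^2\le o(1).\tag{19}$$
By (H3),
$$\mathcal V(\varphi_n)\ge2\kappa^2-2\beta\kappa-\omega_2-2\omega_1\|\dot\varphi_n\|+2\operatorname{Re}\langle rv\varphi_n,\dot\varphi_n\rangle+o(1).\tag{20}$$

Suppose $\mu_*>0$. Then $n\mu_n\to\infty$, and (19) forces $\|\dot\varphi_n\|\to0$. Hence $2\kappa^2\le2\beta\kappa+\omega_2$.

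Suppose $\mu_*=0$. Then $\|f_n\|\to0$ by (16), so Proposition 4 applies. Also $\limsup\|\dot\varphi_n\|\le\kappa$ by (6). Since $2+4\tau=2\theta$, (19) and (20) give
$$2\theta\kappa^2\le2(\beta+\omega_1)\kappa+\frac4\pi\omega_0k+\omega_2 .$$

In either case, dividing by $\kappa^2$ and using $\kappa\ge k$ gives $2\theta\le2s/k+\omega_2/k^2$. This contradicts (2).

### The case $\mu_*=\infty$

By (1), (H3) and Cauchy–Schwarz, we can fix $R$ so large that
$$\mathcal V(\varphi)\ge c_0\|\varphi\|_X^2-C\|\varphi\|^2\qquad(\varphi\in X_R).$$
Suppose that $\psi$ does not vanish identically on $\Omega_{R+2}$. Take $F=\mu r$ and let $\mu\to\infty$. Then $\mathcal N\ge ce^{\mu(R+2)}$ with $c>0$, so $\|rg\|\le Ce^{-\mu}$.

By (18), $\mathcal V(\varphi)\le Ce^{-\mu}\|\varphi\|_X$. Hence $\|\varphi\|_X$ stays bounded. But (17) gives $q(\varphi,\varphi)=\mu^2+o(1)$, a contradiction. So $\psi=0$ on $\Omega_{R+2}$, and Theorem A is proved. ∎

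### Proof of Corollary B

By Theorem A with $\theta=1$, an eigenfunction $\psi$ with eigenvalue $E$ above the stated threshold has compact support. In (b), where we take $v=V$, classical unique continuation gives $\psi=0$.

In (a), choose a real $\zeta\in C_c^\infty(\mathbb R^3)$ equal to one on $\operatorname{supp}\psi$. Then $(H+M\zeta)\psi=(E+M)\psi$ for every $M>0$. Adding $M\zeta$ to $V^\ell$ preserves both the hypotheses and the threshold of [HK, Theorem 6.5]. For large $M$, that theorem gives $\psi=0$. ∎

## 6. Proof of Theorem C

As in the examples of von Neumann–Wigner and Loss–Yau [LY], we choose the solution first and then read off the fields. For $r\ge r_1$, with $r_1$ large, put
$$k=\sqrt E,\qquad t=\log r,\qquad c(r)=\frac{1+t^{-1/8}}r,\qquad\theta_*=\frac sk+\frac{\omega_2}{2k^2}.$$
The failure of (2) means that $\theta_*\ge\theta$. Note that $\int_{r_1}^rc=t+\frac87t^{7/8}+O(1)$. In both constructions we shall have
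$$|\psi|^2+|\Pi\psi|^2\le C\,r^{1-d-\theta_*}\exp(-\theta_*t^{7/8})\qquad(r\geq r_1).\tag{21}$$
This gives the required integrability, including when $\theta_*=\theta$. For $\theta=1$ it puts $\psi$ in the form domain, so $\psi$ is an eigenfunction.

### Part (b)

Define $\pi$-periodic functions by
$$p_0(y)=-\omega_0\operatorname{sgn}\sin2y,\qquad p_2(y)=\frac{\omega_2}k\Big(y-\frac\pi2\Big)\qquad(0<y<\pi),$$
and let $p=p_0+p_2$. Since $p(\pi-y)=-p(y)$, the function
$$g(y)=-\frac1{\sin^2y}\int_0^yp(\xi)\sin^2\xi\,d\xi$$
is $\pi$-periodic and Lipschitz. It satisfies $g'+2g\cot y=-p$. Integration by parts shows that its mean is
$$-\frac1{2\pi}\int_0^\pi p(y)\sin2y\,dy=\frac{\omega_0}\pi+\frac{\omega_2}{4k}=\frac{k\theta_*}2 .$$
Set
$$\psi=r^{-(d-1)/2}\sin(kr)\exp\Big(-\frac1k\int_{r_1}^rc(y)g(ky)\,dy\Big).$$
Then (21) holds. Differentiation gives $(\Delta+E)\psi=V\psi$, with $V=c\,p(kr)+O(r^{-2})$.

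Choose $r_1$ with $\sin kr_1\ne0$. Extend $\psi$ to the ball $r\le r_1$ as a nowhere vanishing real radial $W^{2,\infty}$ function, and put $V=E+\Delta\psi/\psi$ there.

Let $U=c\,p_2(kr)$ for large $r$, and let $v=V-U$. Then $\limsup r|v|=\omega_0$. The distribution $x\cdot\nabla U$ equals $\omega_2+o(1)$ plus nonpositive surface measures of bounded density on the spheres $kr\in\pi\mathbb Z$. By the one-dimensional trace inequality it is a bounded form, and $x\cdot\nabla U\preceq\omega_2$. This proves (b).

### Part (a)

Call a smooth function of $(t,\hat x)$ *slow* if it and each of its derivatives are bounded by powers of $t$. A Cartesian derivative of a slow function is $r^{-1}$ times a slow function. Write $\mathcal E$ for any term that is $O(r^{-3/2})$ together with its first Cartesian derivatives.

**Step 1: a moving frame.** The magnetic field will rotate in the tangent planes of the spheres $r=\text{const}$. Since $S^2$ has no global tangent frame, we omit a small cap and let this cap move.

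For $G\in SU(2)$, define a positively oriented orthonormal frame $f_1,f_2,f_3$ by $G\sigma_jG^*=\sigma\cdot f_j$. We construct slow functions $G\in SU(2)$ and $\chi\in[0,1]$ such that, uniformly in $\hat x$,
$$\partial_tG=O(t^{-1/4}),\qquad f_2=\hat x\ \text{ where }\chi\ne0,\qquad\int_{\log r_1}^T(1-\chi)\,dt=O(T^{3/4}).\tag{22}$$

Let $\zeta:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,\frac12]$ and one on $[1,\infty)$. Let $\vartheta$ be the angle between $\mathbf e_2$ and $\hat x$. For small $\delta$, the functions
$$G_\delta(\hat x)=\exp\Big(-\frac i2\,\zeta\Big(\frac{\pi-\vartheta}\delta\Big)\frac\vartheta{\sin\vartheta}\,\sigma\cdot(\mathbf e_2\times\hat x)\Big),\qquad\chi_\delta(\hat x)=\zeta\Big(\frac{\pi-\vartheta}{2\delta}\Big)$$
are smooth on $S^2$. The rotation defined by $G_\delta(\hat x)$ takes $\mathbf e_2$ to $\hat x$ wherever $\chi_\delta\neq0$.

Let $\mathcal R_t$ be the rotation about $\mathbf e_3$ through the angle $\sqrt t$. With $\delta=t^{-1/4}$, put
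$$G=e^{-i\sqrt t\,\sigma_3/2}\,G_\delta(\mathcal R_t^{-1}\hat x),\qquad\chi=\chi_\delta(\mathcal R_t^{-1}\hat x).$$
These functions are slow and have the first two properties in (22). During the $\ell$-th revolution, the cap $\{\chi<1\}$ has radius $O(\ell^{-1/2})$, and its centre moves along the equator with speed comparable to $\ell^{-1}$. A fixed $\hat x$ therefore spends time $O(\ell^{1/2})$ in the cap. Summing over $\ell\le\sqrt T$ gives the third property.

**Step 2: the spinor.** Put
$$e(y)=\binom{\cos y}{\sin y},\qquad M(y)=\sigma_1\cos2y-\sigma_3\sin2y,\qquad\Sigma(y)=\sigma_3\operatorname{sgn}\sin2y .$$
Then $Me=e'$. Each component of $\Sigma e+\frac2\pi e'$ is orthogonal to $\cos y$ and $\sin y$ on $[0,2\pi]$. Hence there is a real $2\pi$-periodic $z\in W^{2,\infty}$ with
$$z''+z=\Sigma e+\tfrac2\pi e' .$$
From now on, $e,z,M,\Sigma$ are evaluated at $kr$. Define
$$\lambda=\beta\chi+\omega_1+\frac{\omega_2}{2k},\qquad\rho=\exp\Big(-\frac1{2k}\int_{r_1}^rc\,\big(\lambda+\tfrac2\pi\omega_0\big)\Big),$$
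$$\psi=\frac\rho r\,G\big(e+k^{-2}\omega_0c\,z\big),$$
where the integral is taken along rays. The function $\log\rho$ is slow. By (22), $\rho^2\le Cr^{-\theta_*}\exp(-\theta_*t^{7/8})$. Also $|\psi|\sim\rho/r$ and $|\nabla\psi|\le C|\psi|$.

We now compute $\Delta\psi$. Angular derivatives contribute $O(r^{-3/2})|\psi|$. Radial derivatives of $G$ contribute $o(r^{-1})|\psi|$, by (22). Using the equations for $z$ and $\rho$ in the remaining terms, we find
$$(\Delta+E)\psi=c\,G(\omega_0\Sigma-\lambda M)G^*\psi+o(r^{-1})|\psi|.\tag{23}$$
Since $\pi_2(\mathbb C^2\setminus\{0\})=0$, we may extend $\psi$ to a nowhere vanishing function in $W^{2,\infty}_{\rm loc}(\mathbb R^3;\mathbb C^2)$.

**Step 3: the magnetic field.** Let $m=f_1\cos2kr-f_3\sin2kr$, so that $GMG^*=\sigma\cdot m$. The field
$$A_1=-\frac\beta{2k}\,c\chi\,m$$
is tangential. Where $\chi\ne0$, we have $\hat x\times\partial_rm=-2km+O(1/r)$. Therefore
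$$\operatorname{curl}A_1=\beta c\chi\,m+O(r^{-3/2}),\qquad\operatorname{div}A_1=O(r^{-3/2}).$$

We correct $A_1$ so that the current of $\psi$ is exactly divergence free. We have $\operatorname{tr}(G^*\nabla_SG)=0$ and $ee^T=\frac12(1+\sigma_3\cos2kr+\sigma_1\sin2kr)$. Hence
$$a:=\operatorname{Im}\big(e^TG^*(\nabla_SG)e\big)-rA_1=a_1\cos2kr+a_2\sin2kr$$
for some slow tangential fields $a_1,a_2$. Define
$$K=\frac{\rho^2}{2kr^2}(a_1\sin2kr-a_2\cos2kr)$$
for large $r$, and cut it off smoothly so that it vanishes for $r\le r_1$. On $\mathbb R^3$ put
$$J=r^{-1}\partial_rK-r^{-2}(\operatorname{div}_SK)\,\hat x,\qquad A=\frac{\operatorname{Im}(\psi^*\nabla\psi)-J}{|\psi|^2}.$$
Then $A$ is locally Lipschitz, and $\operatorname{div}J=0$ by a direct computation in polar coordinates. Consequently
$$\operatorname{Im}(\psi^*\Pi^2\psi)=-\operatorname{div}\big(\operatorname{Im}(\psi^*\nabla\psi)-A|\psi|^2\big)=0\quad\text{a.e.}\tag{24}$$

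For large $r$ we have $J/|\psi|^2=a/r+\mathcal E$. Since $e$ and $z$ are real, we also have
$$\operatorname{Im}(\psi^*\nabla\psi)/|\psi|^2=\operatorname{Im}\big(e^TG^*(\nabla G)e\big)+\mathcal E.$$
Thus
$$A=A_1+\alpha\hat x+\mathcal E,\qquad\alpha=\operatorname{Im}\big(e^TG^*(\partial_rG)e\big).$$
By (22), $\alpha$ and $\nabla\alpha$ are $o(r^{-1})$. Moreover $\operatorname{curl}(\alpha\hat x)=\nabla\alpha\times\hat x=O(r^{-3/2})$. Since $A_1$ is tangential, $A_1\cdot\nabla\psi=O(r^{-3/2})|\psi|$. It follows that (21) holds and that
$$B=\beta c\chi\,m+O(r^{-3/2}),\qquad\Pi^2\psi=-\Delta\psi+o(r^{-1})|\psi|.\tag{25}$$

**Step 4: the potential.** For large $r$ put
$$v=\omega_0c\,G\Sigma G^*,\qquad W_0=-\omega_1c\,\sigma\cdot m,\qquad U=-\frac{\omega_2}{2k}\,c\,\sigma\cdot m,$$
and cut these off smoothly for smaller $r$. Recall that $(\sigma\cdot\Pi)^2=\Pi^2-\sigma\cdot B$. By (23) and (25), the residual
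$$\Phi=\big((\sigma\cdot\Pi)^2+v+W_0+U-E\big)\psi$$
is locally bounded and is $o(r^{-1})|\psi|$. By (24), $\psi^*\Phi$ is real. The matrix
$$W_1=-\frac{\Phi\psi^*+\psi\Phi^*}{|\psi|^2}+\frac{(\psi^*\Phi)\,\psi\psi^*}{|\psi|^4}$$
is therefore Hermitian, bounded and $o(r^{-1})$, and it satisfies $W_1\psi=-\Phi$. With $W=W_0+W_1$ we obtain $H\psi=E\psi$ exactly.

It remains to check the hypotheses. The fields $B$ and $V$ are bounded, so (1) holds. We have $U\to0$ and
$$\limsup r|B|\le\beta,\quad\limsup r|v|\le\omega_0,\quad\limsup r|W|\le\omega_1,\quad\limsup|x\cdot\nabla U|\le\omega_2 .$$
The projections $P_\pm=\frac12G(1\pm\sigma_3)G^*$ satisfy (H4) for large $R_0$. Finally, the gauge transformation with the locally Lipschitz phase $\int_0^1x\cdot A(yx)\,dy$ achieves (H1). It changes none of $B$, $V$, $|\psi|$ and $|\Pi\psi|$. ∎
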